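\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}

\title{The obstacle problem for porous media equations\\ with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $m>1$, we prove existence and pathwise uniqueness of continuous solutions to the porous media equation on the circle, driven by space-time white noise and reflected at zero. We also show that the times with at least $k$ contact points form a set of Hausdorff dimension $1-k/(m+3)$ if $k<m+3$, and that there are no such times otherwise. The method combines a De Giorgi iteration along exact solutions with the monotonicity of the reflection measure.
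\end{abstract}

\section{Introduction}

Let $m>1$ and $\Phi(r)=|r|^{m-1}r$. We study the obstacle problem
\begin{equation}\label{eq:main}
\begin{cases}
\partial_tu=\partial_x^2\Phi(u)+\dot W+\nu,\quad (t,x)\in(0,\infty)\times\T;\\
u\geq0,\quad\nu\geq0;\\
u(0,x)=\xi(x),\quad x\in\T;\\
\int u\,d\nu=0,
\end{cases}
\end{equation}
where $\T=\R/\mathbb Z$ and $\dot W$ is space-time white noise. The unknowns are the function $u$ and the measure $\nu$. Changing the sign of $u$ gives the problem with an upper obstacle.

One may think of $u$ as the density of a gas in a porous medium, to which mass is added and from which it is removed at random. The measure $\nu$ supplies the mass that keeps the density non-negative. Equations of this form were proposed in \cite{RWZ} in connection with self-organized criticality. The obstacle lies exactly at the level where the diffusion degenerates.

For the heat equation, Nualart and Pardoux \cite{NP} proved that the problem is well posed; see \cite{DP,XZ} for multiplicative noise. Zambotti \cite{Z} described the reflection measure. Dalang, Mueller and Zambotti \cite{DMZ} showed that there are never more than four contact points at one time and that three occur with positive probability. They conjectured that four do not occur. These results on the contact set rest on the explicit invariant measure, the law of a Bessel bridge.

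For porous media equations, the literature concerns noise that is regular in space. R\"ockner, Wang and Zhang \cite{RWZ} constructed a reflected solution for additive Hilbert--Schmidt noise, and proved uniqueness when $\Phi$ is linear. Liu and Tang \cite{LT} proved well-posedness for entropy solutions when the obstacle is constant in space and has the same diffusion coefficient as the solution. That condition makes $\nu$ an $L_2$ function. Du and Liu \cite{DL} and Liu and Zhang \cite{LZ} allowed Radon measures and space-dependent obstacles for conservative noise. The entropy and kinetic formulations in these works need It\^o's formula for convex functions of $u$, and for white noise the correction term in that formula is infinite. For white noise without reflection, we refer to \cite{DGG} for existence and to \cite{OW} for H\"older regularity in the uniformly parabolic case.

Our aim is to solve \eqref{eq:main} with the Skorohod condition in its classical sense, and to find out how the solution touches the obstacle. We show that for every $m>1$ there is exactly one continuous solution, and that the largest number of simultaneous contact points is almost surely $\lceil m\rceil+2$. We know of no earlier published uniqueness theorem for \eqref{eq:main}, nor of a description of its contact set. There are three difficulties.

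The first is regularity. We replace the constants in Kruzhkov's entropies by a monotone family of exact solutions, in the spirit of the adapted entropies of \cite{AP}. The noise then cancels, and De Giorgi's iteration applies. With intrinsic scaling \cite{DiB}, this shows that the solution has its natural size at most scales around every contact point. The selection of such scales is inspired by Talagrand's method, as used in \cite{DMX}.

The second is uniqueness. The difference of two solutions solves an equation whose coefficient vanishes on the common contact set, and the Skorohod condition does not say which of the two measures is larger there. Our argument is probabilistic. When the noise pushes down hard on a small box, both measures must nearly balance the push. This happens with a probability that does not depend on the scale, and it determines their relative density.

The third is that no explicit invariant measure is available. We use instead that a smaller solution has a larger reflection measure. This bounds the mean rate of reflection, and mass balance then fixes the exponents.

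Section 2 gives the notation and the main theorems. In Section 3 we construct the smallest supersolution, and in Section 4 we show that it solves \eqref{eq:main}. Section 5 contains the estimates at contact points. Uniqueness is proved in Section 6, and the contact set is studied in Section 7.

\section{Formulation and main results}

Let $(\Omega,\F,\{\F_t\},\P)$ satisfy the usual conditions, and let $\dot W$ be a white noise with respect to $\{\F_t\}$. When convenient, we extend it to negative times by an independent copy. The letter $\O$ denotes $\T$ or a bounded open interval. Put $Q_\rho:=(-\rho^2,0)\times(-\rho,\rho)$, $Q:=Q_1$, and
\[
\alpha:=\frac1{m+1},\qquad z:=1+2\alpha=2-(m-1)\alpha,\qquad\beta:=\frac2{2m+1}.
\]
Thus $\alpha<\beta<1/m$ and $\alpha/z=1/(m+3)$.

For $D=J\times\O$, with $J$ an interval, let $\|A\|_D$ be the sum of $\sup_D|A|$ and the Lipschitz constant of $A$ for the metric $|t-t'|^{1/8}+|x-x'|^{1/4}$. For a distribution $F$ on $D$, set
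\[
[F]_D:=\inf\{\|A\|_D+\|B\|_D:\ F=\partial_tA+\partial_x^2B\}.
\]
If $Z$ is the heat potential of $F\mathbf 1_D$, then $[F]_D\leq2\|Z\|_D$. So on bounded $D$, bounded functions have finite norm, and $[\dot W]_D$ has Gaussian tails.

The \emph{$(\lambda,r)$-rescaling at $p=(t_0,x_0)$} replaces $u$ and $F$ by
\[
\lambda^{-1}u(t_0+\lambda^{1-m}r^2t,\,x_0+rx),\qquad\tilde F:=\lambda^{-m}r^2F(t_0+\lambda^{1-m}r^2t,\,x_0+rx).
\]
It preserves the equation $\partial_tu=\partial_x^2\Phi(u)+F+\nu$, and it divides $A$, $B$ and the mass of $\nu$ by $\lambda$, $\lambda^m$ and $\lambda r$. For $\lambda=r^\alpha$ the time scale is $r^z$, and we write $\tilde F=F_{p,r}$. Then $\dot W_{p,r}$ is again a white noise. We have
\begin{equation}\label{eq:scale}
[\tilde F]_Q\leq K^{-1}[F_{p,r}]_Q\qquad\text{if }\lambda=Kr^\alpha,\ K\geq1.
\end{equation}
For fixed $\lambda$, subtracting constants from $A$ and $B$ shows that $[\tilde F]=O(r^{1/4})$ on bounded rectangles as $r\to0$.

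\begin{assumption}\label{ass}
We have $m>1$, and the initial value $\xi$ is a bounded, continuous, non-negative deterministic function.
\end{assumption}

\begin{defn}\label{def:sol}
A solution of $\Pi(F,\xi)$ on $[s,T]\times\T$ is a pair $(u,\nu)$ such that

(i) $u$ is continuous and non-negative, $u(s)=\xi$, and $\nu$ is a non-negative Radon measure on $(s,T)\times\T$;

(ii) $\partial_tu=\partial_x^2\Phi(u)+F+\nu$ in the sense of distributions;

(iii) $\int u\,d\nu=0$.

\noindent A solution of \eqref{eq:main} is an adapted pair which almost surely solves $\Pi(\dot W,\xi)$ on $[0,T]\times\T$ for every $T$.
\end{defn}

The main results are the following.

\begin{thm}\label{thm:wp}
Under Assumption \ref{ass}, problem \eqref{eq:main} has a solution $(u,\nu)$, and any two solutions agree almost surely. If $(\tilde u,\tilde\nu)$ is the solution with initial value $\tilde\xi$, then almost surely
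\[
\|(u(t)-\tilde u(t))^+\|_{L_1(\T)}\leq\|(\xi-\tilde\xi)^+\|_{L_1(\T)},\qquad t\geq0.
\]
\end{thm}

For integers $k\geq1$, let
\[
\mathcal T_k:=\{t>0:\ u(t,\cdot)\text{ has at least $k$ zeros}\}.
\]

\begin{thm}\label{thm:contact}
Under Assumption \ref{ass}, the following hold almost surely.

(i) If $k\geq m+3$, then $\mathcal T_k$ is empty.

(ii) The set $\mathcal T_1$ is unbounded. If $k<m+3$, then for every open interval $J$ that meets $\mathcal T_1$,
\[
\dim_H(\mathcal T_k\cap J)=1-\frac k{m+3}.
\]
In particular, the largest number of simultaneous contact points is $\lceil m\rceil+2$.
\end{thm}

\begin{rem}
The measure $\nu$ lives on a set of times of dimension $(m+2)/(m+3)$. It is therefore singular, in contrast to the measure in \cite{LT}. When $m$ is an integer, (i) includes the critical case $k=m+3$, which a first moment estimate does not decide.
\end{rem}

\begin{rem}
The proofs use that the noise is additive, the obstacle is zero and the space dimension is one. We make no claim outside this setting.
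\end{rem}

\section{Approximation}

This section and the next are deterministic, except for the last paragraph of Section 4. Let $D=(s,T)\times\O$ and $[F]_D<\infty$. We begin with the equation without obstacle,
\begin{equation}\label{eq:free}
\partial_tY=\partial_x^2\Phi(Y)+F.
\end{equation}

\begin{lem}\label{lem:family}
Let $\O=\T$ or $(-1,1)$, let $0<\kappa_0<\kappa_1$ and $\delta>0$. There is $\epsilon>0$, independent of $s$ and $T$, with the following property. If $[F]_D\leq\epsilon$, then \eqref{eq:free} has continuous solutions $Y_\kappa$ on $\bar D$, $\kappa\in[\kappa_0,\kappa_1]$, such that
\[
|Y_\kappa-\kappa|\leq\delta,\qquad Y_{\kappa'}-Y_\kappa\geq\tfrac12(\kappa'-\kappa)\quad\text{for }\kappa'>\kappa.
\]
\end{lem}

\begin{proof}
Write $F=\partial_tA+\partial_x^2B$. Embed $\O$ in a circle $\T'$, and extend $A,B$ to $\R\times\T'$ without increasing their norms. Let $X$ be the space of functions with $\|\cdot\|_{\R\times\T'}<\infty$. For $c>0$ and $g\in X$, let $S_cg$ be the bounded solution with zero spatial mean of $\partial_ty=c\partial_x^2y+\partial_x^2g$. By the Schauder estimates \cite{LSU} and the spectral gap on $\T'$, the operator $S_c$ is bounded on $X$. It annihilates constants, and $I+(c-1)S_c$ is the inverse of $I-(c-1)S_1$.

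The function $Y=\kappa+A+y$ solves \eqref{eq:free} if
\[
y-S_1\big[\Phi(\kappa+A+y)-y+B\big]=0.
\]
The left side is a $C^1$ function of $(\kappa,A,B,y)$ near $[\kappa_0,\kappa_1]\times\{0\}$. It vanishes on that set, where its derivative in $y$ is $I-(\Phi'(\kappa)-1)S_1$. The implicit function theorem gives a $C^1$ solution $y(\kappa,A,B)$ for small $A,B$, with $y(\kappa,0,0)=0$. Hence $y$ and $\partial_\kappa y$ tend to zero with $(A,B)$, uniformly in $\kappa$.
\end{proof}

By the $(M,1)$-rescaling and the oddness of $\Phi$, there are also solutions $Y^\pm$ of \eqref{eq:free} with
\begin{equation}\label{eq:barrier}
|Y^\pm\mp M|\leq M/2\quad\text{on }\bar D,\qquad\text{whenever }M\geq C(1+[F]_D).
\end{equation}
Any other interval $\O$ is reduced to $(-1,1)$ by scaling.

We shall use a local form of the $H^{-1}$ energy identity. Suppose that $\partial_tw=\partial_x^2\pi+\mu$ with smooth $w,\pi,\mu$. Let $\chi$ be a cutoff with spatial support in an interval $I$, and let $-\partial_x^2V=\chi w$ with $V=0$ on $\partial I$. Then
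\begin{equation}\label{eq:energy}
\frac12\frac d{dt}\int|V_x|^2+\int\chi^2\pi w=\int\big(\chi_twV+2\chi_x\pi V_x+\chi_{xx}\pi V+\chi V\mu\big),
\end{equation}
and $|V|+|V_x|\leq C\|\chi w\|_{L_1(I)}$.

\begin{lem}\label{lem:compact}
Let $v_j$ be uniformly bounded on $D$, with $\partial_t(v_j-A_j)=\partial_x^2(\Phi(v_j)+B_j)+\nu_j$. Suppose that $A_j\to A$ and $B_j\to B$ uniformly, and that the measures $\nu_j\geq0$ tend to zero vaguely. Then a subsequence of $v_j$ converges in $L_1(D)$.
\end{lem}

\begin{proof}
We may assume that $v_j\rightharpoonup v$ and $\Phi(v_j)\rightharpoonup P$. Put $w_j=v_j-v-A_j+A$ and $\pi_j=\Phi(v_j)-P+B_j-B$, so that $\partial_tw_j=\partial_x^2\pi_j+\nu_j$. Take $\chi\in C_c^\infty(D)$ as above. For smooth $\phi(x)$, the functions $t\mapsto\int\chi w_j\phi$ are bounded in $BV$ and tend weakly to zero, so they tend to zero in $L_1$. As $(-\partial_x^2)^{-1}$ is compact from $L_2$ to $H^1$, we get $V_j\to0$ in $L_1(s,T;H^1)$. After mollification, \eqref{eq:energy} gives $\iint\chi^2\pi_jw_j\to0$. Therefore $\iint\chi^2(\Phi(v_j)-\Phi(v))(v_j-v)\to0$, which proves the claim.
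\end{proof}

\begin{lem}\label{lem:kato}
Let $a$ be measurable with $0<\inf a\leq\sup a<\infty$, and let $g\geq0$ be bounded. Let $w$ be bounded on $[t_1,t_2]\times I$ and weakly continuous in time, with $\partial_tw=\partial_x^2(aw)-g$. Then for $0\leq\varphi\in C_c^\infty([t_1,t_2]\times I)$,
\[
\int w^+\varphi\,dx\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int w^+(\varphi_t+a\varphi_{xx}).
\]
\end{lem}

\begin{proof}
Choose $\chi\in C_c^\infty(I)$ equal to one near the support of $\varphi$. Then $\tilde w=\chi w$ solves $\partial_t\tilde w=\partial_x^2(a\tilde w)+f$, where
\[
f=-2\partial_x(\chi'aw)+\chi''aw-\chi g\in L_2(t_1,t_2;H^{-1}(I)).
\]
Take smooth $a_j\to a$ a.e., with the same bounds. Take smooth $f_j\to f$ in $L_2(t_1,t_2;H^{-1})$, with $f_j\leq0$ on the support of $\varphi$. Let $w_j$ solve the corresponding Dirichlet problem, with smooth initial values that tend to $\tilde w(t_1)$ in $L_2$. The error $e=w_j-\tilde w$ satisfies
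\[
\frac12\frac d{dt}\|e\|_{H^{-1}}^2+\int a_je^2=\int(a-a_j)\tilde we+(f_j-f,e)_{H^{-1}}.
\]
So $e\to0$ in $L_2$ and in $C([t_1,t_2];H^{-1})$. The claim holds for $(w_j,a_j)$ by Kato's inequality. It passes to the limit, since the term at $t_2$ is weakly lower semicontinuous.
\end{proof}

Write $F=\partial_tA+\partial_x^2B$. If $\O$ is an interval, fix a boundary value $b\leq0$, and subtract from $B$ a function affine in $x$ so that $B=0$ on $\partial\O$. On $\T$ put $b=0$. A \emph{free solution} is a bounded function $v$, weakly continuous in time, such that
\begin{equation}\label{eq:dir}
\frac d{dt}\int(v-A)\varphi=\int\big(\Phi(v)-\Phi(b)+B\big)\varphi''\qquad\text{for }\varphi\in C^2(\bar\O),\ \varphi|_{\partial\O}=0.
\end{equation}
A \emph{supersolution} is a bounded $v'$ with $\partial_tv'\geq\partial_x^2\Phi(v')+F$ in $D$. It has weak one-sided limits in time, and $v'(t-)\leq v'(t+)$.

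\begin{lem}\label{lem:dir}
For each bounded initial value there is a unique free solution $v$. Let $v'$ be a supersolution with $v'(s+)\geq v(s)$. Suppose that $\O=\T$, or that $v'\geq b$, or that $v'$ is a free solution with the same $b$. Then $v\leq v'$. The symmetric statement holds for subsolutions.
\end{lem}

\begin{proof}
In each case $v'$ satisfies \eqref{eq:dir} with ``$\geq$'' for $\varphi\geq0$. When $v'\geq b$, this follows by mollifying and integrating by parts on slightly smaller intervals. The boundary terms are at least $-o(1)$, because $\Phi(v')-\Phi(b)+B\geq B$.

The rest is the usual duality argument \cite[Chapter 6]{V}. Write $\Phi(v)-\Phi(v')=a(v-v')$ with $a\geq0$ bounded. Choose smooth $a_j>0$ with $(a_j-a)/\sqrt{a_j}\to0$ in $L_2$. Test with the solution of the backward Dirichlet problem $\varphi_t+a_j\varphi_{xx}=0$, $\varphi(t)=\psi$, where $0\leq\psi\in C_c^\infty(\O)$. Since $\varphi\geq0$ and $\iint a_j\varphi_{xx}^2\leq\|\psi'\|_{L_2}^2$, we obtain $\int(v-v')(t)\psi\leq0$.

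For smooth $A,B$, existence is classical \cite[Chapter 5]{V}. In general, approximate $A,B$ uniformly by smooth functions with bounded norms. The solutions are uniformly bounded, by comparison with the barriers \eqref{eq:barrier}, and Lemma \ref{lem:compact} allows us to pass to the limit.
\end{proof}

We now add the obstacle. Let $u_n$ start from $\xi$, evolve as a free solution between the times $t_j\in2^{-n}\mathbb Z$, and be replaced by its positive part at those times. Thus
\[
\partial_tu_n=\partial_x^2\Phi(u_n)+F+\nu_n,\qquad\nu_n=\sum_{t_j>s}\delta_{t_j}(dt)\,u_n(t_j-,x)^-dx.
\]

\begin{prop}\label{prop:min}
The functions $u_n$ increase to a function $u$, and $\nu_n$ converges vaguely to $\nu=\partial_tu-\partial_x^2\Phi(u)-F$. The function $u$ is the smallest non-negative supersolution with $u(s+)\geq\xi$. In particular it does not depend on $A$, $B$ or $b$.

Let $(u',\nu')$ correspond to $(\O',\xi',F')$, where $\O\subset\O'$, $\xi\leq\xi'$, and $F'-F$ is a bounded non-negative function. Then
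\begin{equation}\label{eq:mono}
u\leq u'\quad\text{and}\quad\nu'\leq\nu\qquad\text{on }(s,T)\times\O.
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:dir} on one time step after another. It gives $u_n\leq u_{n+1}$. It also gives $Y^-\leq u_n\leq Y^+$, with $M=C(1+\|\xi\|_\infty+|b|+[F]_D)$ in \eqref{eq:barrier}. So the limits exist, and $u$ is a supersolution with $u(s+)\geq\xi$. Since $u_n(t_j)\geq0$, identity \eqref{eq:dir} gives $\int u_n(t)\varphi\geq-o(1)$ for $0\leq\varphi\in C_c^\infty(\O)$. Hence $u\geq0$. Again by Lemma \ref{lem:dir}, every non-negative supersolution $v$ with $v(s+)\geq\xi$ lies above each $u_n$.

For \eqref{eq:mono}, if $\O$ is an interval, choose $b$ below the uniform lower bound of the functions $u_n'$. Then $u_n\leq u_n'$, and hence $\nu_n'\leq\nu_n$.
\end{proof}

We call $(u,\nu)$ the \emph{minimal solution}; smallest supersolutions also appear in the deterministic theory \cite{AL}. A pair is \emph{admissible} if it is a minimal solution, or a solution on $\T$ in the sense of Definition \ref{def:sol}. We use the same word for restrictions and rescalings of such pairs.

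\begin{prop}\label{prop:entropy}
Let $(v,\nu)$ be admissible with initial value $\xi$ and forcing $F-g$, where $g\geq0$ is bounded. Let $Y$ be a continuous solution of \eqref{eq:free} on the closure of a rectangle $D'\subset D$, with $\inf Y>0$. Then, in $D'$,
\begin{align}
\partial_t(v-Y)^+&\leq\partial_x^2(\Phi(v)-\Phi(Y))^+,\label{eq:K}\\
\partial_t(Y-v)^+&\leq\partial_x^2(\Phi(Y)-\Phi(v))^+-\nu\qquad\text{if }g=0.\label{eq:K'}
\end{align}
If $D'$ starts at time $s$ and $\xi\leq Y(s)$, then \eqref{eq:K} remains true when the positive parts are extended by zero to $t<s$. If $\xi\geq Y(s)$, the same holds for \eqref{eq:K'} with $\nu$ omitted. Finally, if $\O=\T$ or $(-1,1)$, then
\begin{equation}\label{eq:bound}
\|v\|_{L_\infty(D)}\leq C(1+\|\xi\|_\infty+[F]_D).
\end{equation}
\end{prop}

\begin{proof}
Since $\inf Y>0$, the quotient $(\Phi(r)-\Phi(Y))/(r-Y)$ is bounded above and away from zero for bounded $r$. For the minimal solution, apply Lemma \ref{lem:kato} to $u_n-Y$ on each time step, and also to $Y-u_n$ when $g=0$. At a time $t_j$ the function $(u_n-Y)^+$ does not change, and $(Y-u_n)^+$ decreases. Letting $n\to\infty$ gives \eqref{eq:K} and the two extensions.

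For a solution in the sense of Definition \ref{def:sol}, Lemma \ref{lem:kato} applies locally in $\{v>0\}$, while $(v-Y)^+$ vanishes near $\{v=0\}$. A partition of unity gives \eqref{eq:K}, and the extensions follow from continuity. In both cases, subtracting the equation for $v-Y$ from \eqref{eq:K} gives \eqref{eq:K'}.

For minimal solutions, \eqref{eq:bound} follows from \eqref{eq:mono} and $u_n\leq Y^+$. For the others, integrate \eqref{eq:K} over $\T$ with $Y=Y^+$.
\end{proof}

\section{Existence of solution}

\begin{lem}\label{lem:DG}
For each $\delta\in(0,1)$ there is $\epsilon>0$ with the following property. Let $c\in[0,1]$, $\tau\in(0,1]$, $D=(-\tau,0)\times(-1,1)$ and $[F]_D\leq\epsilon$. Let $0\leq v\leq1$ be admissible on $D$ with forcing $F-g$, where $g\geq0$ is bounded. Suppose that $\|(v-c)^+\|_{L_1(D)}\leq\epsilon$, and that either $\tau=1$, or $-\tau$ is the initial time and $\xi\leq c$. Then $v\leq c+\delta$ a.e.\ in $D\cap Q_{1/2}$.

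If $g=0$, the symmetric hypotheses $\|(c-v)^+\|_{L_1(D)}\leq\epsilon$ and $\xi\geq c$ give $v\geq c-\delta$ there.
\end{lem}

\begin{proof}
Use Lemma \ref{lem:family} on $[\delta/4,2]$, with $|Y_\kappa-\kappa|\leq\delta/8$. Put $\kappa_n=c+\frac34\delta-2^{-n-1}\delta$ and
\[
w_n=(v-Y_{\kappa_n})^+,\qquad\pi_n=(\Phi(v)-\Phi(Y_{\kappa_n}))^+,
\]
extended by zero to $Q$. Constants below depend only on $\delta$ and $m$. We have $C^{-1}w_n\leq\pi_n\leq Cw_n$, and $\partial_tw_n\leq\partial_x^2\pi_n$ in $Q$ by \eqref{eq:K}.

Let $\rho_n=(1+2^{-n})/2$ and $E_n=\|w_n\|_{L_1(Q_{\rho_n})}$. Let $\chi\geq0$ equal one on $Q_{\rho_{n+1}}$ and vanish near the parabolic boundary of $Q_{\rho_n}$, with $\|\chi\|_{C^2}\leq C4^n$. Testing with $\chi$ gives $\sup_t\int\chi w_n\leq C4^nE_n$. Now mollify, using only earlier times, and apply \eqref{eq:energy}. Its last term is non-positive, since $V\geq0$ and $\mu\leq0$. We obtain
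\[
\|w_n\|_{L_2(Q_{\rho_{n+1}})}^2\leq C16^nE_n^2.
\]
On $\{w_{n+1}>0\}$ we have $w_n\geq2^{-n-3}\delta$. As $w_{n+1}\leq1$, Chebyshev's inequality gives $E_{n+1}\leq C64^nE_n^2$. Since $E_0\leq\epsilon$, we get $E_n\to0$ if $\epsilon$ is small. This proves the first claim.

The second claim is trivial if $c\leq\delta$. Otherwise repeat the argument with $(Y_{\kappa_n}-v)^+$ and $\kappa_n=c-\frac34\delta+2^{-n-1}\delta$, using \eqref{eq:K'}.
\end{proof}

We quote one result on the deterministic equation. If $0\leq\bar v\leq1$ is a distributional solution of $\partial_t\bar v=\partial_x^2\bar v^m$ in $Q$, then $\bar v$ is continuous \cite{DK}, and $|\partial_x\bar v^{m-1}|\leq C_m$ in $Q_{7/8}$. The latter is Aronson's local estimate \cite{A} for positive classical solutions, extended by approximation from above. So $\bar v^m$ is Lipschitz in $x$. Testing the equation with a bump of width $|t-t'|^{m/(m+1)}/8$ then gives
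\begin{equation}\label{eq:det}
|\bar v(t,x)-\bar v(t',x')|\leq C_m\big(|x-x'|^{1/m}+|t-t'|^{1/(m+1)}\big)\qquad\text{in }Q_{3/4}.
\end{equation}

\begin{lem}\label{lem:approx}
For each $\delta>0$ there is $\epsilon>0$ with the following property. If $0\leq v\leq1$ is admissible on $Q$ with forcing $F$, and $[F]_Q\leq\epsilon$, then there is a function $\bar v$ satisfying \eqref{eq:det} with $|v-\bar v|\leq\delta$ a.e.\ in $Q_{1/2}$.
\end{lem}

\begin{proof}
Suppose that $(v_j,\nu_j)$ are counterexamples with $[F_j]_Q\to0$. Given $\kappa>0$, Lemma \ref{lem:family} provides, for large $j$, a solution with $\kappa/2\leq Y\leq2\kappa$. By \eqref{eq:K'}, $\limsup_j\nu_j(\varphi)\leq C_\varphi(\kappa+\kappa^m)$ for each test function $\varphi\geq0$. Thus $\nu_j\to0$. By Lemma \ref{lem:compact}, a subsequence of $v_j$ converges in $L_1(Q)$ to a solution $\bar v$ of the deterministic equation.

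Choose $\rho\leq1/4$ so that $\bar v$ oscillates by at most $\delta/3$ on $p+Q_\rho$ for all $p\in\overline{Q_{1/2}}$. Apply Lemma \ref{lem:DG} after the $(1,\rho)$-rescaling at $p$, with $c=\bar v(p)\pm\delta/3$ truncated to $[0,1]$. For large $j$ it gives $|v_j-\bar v(p)|\leq2\delta/3$ on $p+Q_{\rho/2}$. Finitely many of these sets cover $Q_{1/2}$, which is a contradiction.
\end{proof}

\begin{thm}\label{thm:exist}
The minimal solution is continuous on $[s,T)\times\O$, with $u(s)=\xi$ and $\int u\,d\nu=0$. For $s'\in(s,T)$, its restriction to $t\geq s'$ is the minimal solution with initial value $u(s')$.
\end{thm}

\begin{proof}
Let $\lambda=1+\|u\|_\infty$. The $(\lambda,r)$-rescaling makes the forcing as small as we like. By Lemma \ref{lem:approx}, the essential oscillation of $u$ at each point of $D$ is at most $2\lambda\delta$, for every $\delta$. Near $(s,x)$, rescale so that the initial time becomes $-\tau$, with $\tau\leq\epsilon/2$, and apply Lemma \ref{lem:DG} with $c=\xi(x)/\lambda\pm\delta$, truncated to $[0,1]$. It follows that $u$ has a continuous version with $u(s)=\xi$.

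If $u(p)>0$, then Lemma \ref{lem:family} gives a solution with $0<Y<u$ near $p$, and \eqref{eq:K'} shows that $\nu=0$ near $p$.

The restriction of $u$ is a supersolution, so it lies above the minimal solution started from $u(s')$. Conversely, $u$ followed by that solution after time $s'$ is a supersolution, so it lies above $u$.
\end{proof}

From now on the forcing is $\dot W$ unless we say otherwise. By uniqueness and Lemma \ref{lem:compact}, free solutions depend measurably on their data. So a minimal solution up to time $t$ is a measurable function of $\xi$ and of the noise in $(s,t)\times\O$. On $\T$ it therefore solves \eqref{eq:main}. By Theorem \ref{thm:exist}, minimal solutions have the strong Markov property. Continuity implies that $\nu$ charges no time slice. By \eqref{eq:bound} and the equation, the mass of $\nu$ on a compact set has moments of all orders.

\section{Estimates at contact points}

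In this section $\O=\T$ or $(-1,1)$, and correspondingly $\O_0=\T$ or $[-\frac12,\frac12]$. Solutions start at time $0$. On $\T$, $|x-y|$ denotes the distance.

\begin{defn}
Let $K\geq1$. A function $f$ is \emph{$(K,r)$-low at $x$} if
\[
f(y)\leq Kr^\alpha(1+|y-x|/r)^\beta\qquad\text{for all $y$ in its domain}.
\]
Let $p=(t,x)$ be a zero of $v$. The scale $r$ is \emph{$K$-good at $p$} if $r^z\leq t$, $[\dot W_{p,r}]_Q\leq K$, and $v(s)$ is $(K,r)$-low at $x$ for all $s\in[t-r^z/K,t]$.
\end{defn}

Since $\beta<1/m$, we have $(2-(m-1)\beta)/(m+1)>\beta$. So Lemma \ref{lem:approx} and \eqref{eq:det} give $\theta\leq1/8$, with $1/\theta$ an integer, and $\epsilon_0\in(0,1)$ with the following property. If $v$ is admissible with forcing $F$, then
\begin{equation}\label{eq:decay}
v\leq1\text{ on }Q,\ \ [F]_Q\leq\epsilon_0,\ \ v(0,0)=0
\quad\Longrightarrow\quad
v\leq\theta^\beta\text{ on }(-\theta^{2-(m-1)\beta},0]\times(-\theta,\theta).
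\end{equation}
Put $r_j:=\theta^j$.

\begin{prop}\label{prop:good}
Let $v$ be admissible with deterministic initial value, and let $\Gamma=[t_0,T]\times\O_0$ with $t_0>0$. For all $L,\delta>0$ there are constants $K,C$ such that, with probability at least $1-Ce^{-Ln}$, the following holds. At every zero of $v$ in $\Gamma$, all but at most $\delta n$ of the scales $r_1,\dots,r_n$ are $K$-good.
\end{prop}

\begin{proof}
Fix $j_0\geq1$ with $r_{j_0}^z<t_0$. For a zero $p=(t,x)\in\Gamma$, put $N_j=[\dot W_{p,r_j}]_Q$ and
\[
K_{j_0}=\max\{1,\ r_{j_0}^{-\alpha}\|v\|_\infty,\ N_{j_0}/\epsilon_0\},\qquad
K_{j+1}=\max\{1,\ \theta^{\beta-\alpha}K_j,\ N_{j+1}/\epsilon_0\},
\]
where $\|v\|_\infty$ is taken up to time $T$. Let $\lambda_j=K_jr_j^\alpha$, so that $\lambda_{j+1}\geq\theta^\beta\lambda_j$. By induction, using \eqref{eq:scale} and \eqref{eq:decay},
\[
v\leq\lambda_j\quad\text{on }(t-K_j^{1-m}r_j^z,\,t]\times(x-r_j,x+r_j).
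\]
These rectangles are nested, $v\leq\lambda_{j_0}$ everywhere, and $\lambda_i\leq(r_i/r_j)^\beta\lambda_j$ for $i\leq j$. Hence $r_j$ is $\max\{K_j/\theta,K_j^{m-1}\}$-good at $p$. Moreover,
\[
\sum_{j=j_0}^nK_j\leq C\Big(n+\|v\|_\infty+\sum_{j=j_0}^nN_j\Big).
\]
By \eqref{eq:bound}, $\P(\|v\|_\infty>n)\leq Ce^{-cn^2}$. So it suffices to show that $\sup_{p\in\Gamma}\sum_{j\leq n}N_j\leq C_Ln$ with probability at least $1-Ce^{-Ln}$. Markov's inequality, applied to the numbers $K_j$, then completes the proof.

Let $D_*=(-2,2)^2$, and let $Z(F)$ be the heat potential of $F\mathbf 1_{D_*}$. Take a grid in $\Gamma$ of mesh $r_n^z\times r_n$. It has at most $e^{Cn}$ points. If $q$ is a grid point nearest to $p$, then
\[
\sum_{j\leq n}N_j\leq2\mathcal N_q(\dot W),\qquad\mathcal N_q(F):=\sum_{j\leq n}\|Z(F_{q,r_j})\|_{D_*}.
\]
The functional $\mathcal N_q$ is a seminorm, and $\E\mathcal N_q(\dot W)\leq Cn$ by scaling.

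We bound it on $L_2$. By the parabolic Sobolev embedding \cite{LSU}, $\|Z(g)\|_{D_*}\leq C\|g\|_{L_{7/4}(D_*)}$. Let $D_i$ be the rectangle around $q$ that corresponds to $D_*$ at scale $r_i$, and let $a_i=\|g\|_{L_2(D_i\setminus D_{i+1})}$. The map $g\mapsto g_{q,r}$ preserves the $L_2$ norm, so H\"older's inequality gives
\[
\|Z(g_{q,r_j})\|_{D_*}\leq C\sum_{i\geq j}\theta^{(i-j)(1+z)/14}a_i.
\]
Thus $\mathcal N_q(g)\leq C\sqrt n\|g\|_{L_2}$. Gaussian concentration \cite{B} yields $\P(\mathcal N_q(\dot W)>Cn+\Lambda n)\leq e^{-c\Lambda^2n}$. For large $\Lambda$ we can sum this over the grid.
\end{proof}

The next three lemmas describe what happens after a time at which the solution is low. In all of them $r\leq1/8$ and $x\in\O_0$, and the constants do not depend on $r$ or $x$.

\begin{lem}\label{lem:stay}
For each $K$ there is $K'$, and for each $(r,x)$ a Borel set $G$ of distributions on $(0,3r^z)\times\O$, such that $\P(\dot W\in G)\geq3/4$ and the following holds. Let $F\in G$, let $g\geq0$ be bounded, and let $v$ be admissible with forcing $F-g$. If $v(0)$ is $(K,r)$-low at $x$, then $v(t)$ is $(K',r)$-low at $x$ for all $t\leq3r^z$.
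\end{lem}

\begin{proof}
Put $\rho_i=2^ir$ and $\lambda_i=K_12^{i\beta}r^\alpha$ for $0\leq i\leq i_*$, where $1/16<\rho_{i_*}\leq1/8$. By \eqref{eq:bound}, we can choose $K_1\geq8K$ so that $v\leq\lambda_{i_*}$ on $[0,3r^z]\times\O$, for all $F$ in a set of probability at least $7/8$.

Suppose that $v\leq\lambda_i$ for $|y-x|<\rho_i$, and make the $(\lambda_i,\rho_i)$-rescaling at $p=(3r^z,x)$. The initial value becomes at most $1/4$, and the time interval has length
\[
\tau_i=3K_1^{m-1}2^{-i(2-(m-1)\beta)}.
\]
Let $\epsilon\leq1/4$ be given by Lemma \ref{lem:DG} for $\delta=1/4$. For $F=\dot W$ and $\tau_i\leq1$, the rescaled forcing has norm at most $2^{-i(\beta-\alpha)}[\dot W_{p,\rho_i}]_Q$, by \eqref{eq:scale}. So there is $i_0=i_0(K)$ such that $\tau_i\leq\epsilon/2$ for $i\geq i_0$, and such that, with probability at least $7/8$, all these norms with $i_0\leq i\leq i_*$ are at most $\epsilon$.

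Let $G$ be the intersection of the two sets. For $i\geq i_0$, Lemma \ref{lem:DG} with $c=1/4$ gives $v\leq\lambda_i/2\leq\lambda_{i-1}$ for $|y-x|<\rho_{i-1}$. Downward induction proves the claim with $K'=2^{i_0+1}K_1$.
\end{proof}

Fix a non-zero $\varphi\in C_c^\infty((1,2)\times(-1,1))$ with $0\leq\varphi\leq1$, and put $\varphi_r(t,y)=\varphi(t/r^z,(y-x)/r)$.

\begin{lem}\label{lem:push}
For each $K$ there is $C_1$ with the following property. For every $\Lambda>0$ there is an event $H$, determined by the noise in $(0,3r^z)\times\O$, with $\P(H)\geq c(\Lambda)>0$, on which
\[
-\dot W(\varphi_r)\geq\Lambda r^{1+\alpha}\qquad\text{and}\qquad|\nu(\varphi_r)+\dot W(\varphi_r)|\leq C_1r^{1+\alpha}
\]
for every admissible pair $(v,\nu)$ such that $v(0)$ is $(K,r)$-low at $x$.
\end{lem}

\begin{proof}
Let $g=\Lambda r^{1+\alpha}\varphi_r/\|\varphi_r\|_{L_2}^2$. Then $\|g\|_{L_2}=\Lambda/\|\varphi\|_{L_2}$. Put
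\[
H=\{\dot W+g\in G,\ (\dot W+g)(\varphi_r)\leq0\}.
\]
The same event with $g=0$ has probability at least $1/4$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, $\P(H)\geq\frac1{16}\exp(-\|g\|_{L_2}^2)$.

On $H$ the first inequality is clear. Lemma \ref{lem:stay} with $F=\dot W+g$ gives $v\leq2K'r^\alpha$ on the support of $\varphi_r$, and $K'$ does not depend on $\Lambda$. The second inequality now follows from
\[
\nu(\varphi_r)+\dot W(\varphi_r)=-\iint\big(v\,\partial_t\varphi_r+\Phi(v)\,\partial_x^2\varphi_r\big),
\]
because $m\alpha+z-1=1+\alpha$.
\end{proof}

\begin{lem}\label{lem:lower}
For each $K$ and each open interval $I\subset(-1,1)$ there is $c>0$ with the following property. If $\xi$ is $(K,r)$-low at $x$, then the minimal solution satisfies
\[
\E\,\nu(J\times(x+rI))\geq c\,r^{-\alpha}|J|\qquad\text{for all intervals }J\subset(2r^z,3r^z].
\]
\end{lem}

\begin{proof}
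Write $I_r=x+rI$. Let $(u',\nu')$ be the minimal solution started from $\xi'(y)=K'r^\alpha(1+|y-x|/r)^\beta$. Apply Lemma \ref{lem:push} to it, with $\varphi$ supported in $(1,2)\times I$ and $\Lambda=C_1+1$. This gives $\E\nu'([r^z,2r^z]\times I_r)\geq cr^{1+\alpha}$.

For each $a\in[0,2r^z]$, Lemma \ref{lem:stay} gives $\P(u(a)\leq\xi')\geq3/4$. By the Markov property and \eqref{eq:mono},
\[
\E\nu(J\times I_r)\geq\tfrac34\,\E\nu'((J-a)\times I_r).
\]
Integrate over $a$. Each $t\in[r^z,2r^z]$ belongs to $J-a$ for a set of $a$ of measure $|J|$. Hence $2r^z\E\nu(J\times I_r)\geq\frac34c\,r^{1+\alpha}|J|$.
\end{proof}

\section{Uniqueness of solution}

\begin{thm}\label{thm:order}
Let $(u,\nu)$ be the minimal solution on $\T$, and let $(\tilde u,\tilde\nu)$ be any solution of \eqref{eq:main} with the same initial value. Then $\tilde\nu\leq\nu$ almost surely.
\end{thm}

\begin{proof}
By minimality, $u\leq\tilde u$. Fix $0<t_0<T$ and put $\varrho=\nu+\tilde\nu$. Both measures are adapted and charge no time slice. By \eqref{eq:bound}, their masses up to time $T$ are integrable. So $R(E):=\E\varrho(E)$ is a finite measure on the predictable subsets of $\Omega\times(t_0,T]\times\T$. Let $h$, with $|h|\leq1$, be the predictable density of $\E(\nu-\tilde\nu)$ with respect to $R$. For each arc $I$, the process $(\nu-\tilde\nu-h\varrho)((t_0,t]\times I)$ is a continuous martingale of finite variation, so it vanishes. Hence $\nu-\tilde\nu=h\varrho$ almost surely.

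Fix $\epsilon\in(0,1/2)$ and let $E=\{h<-2\epsilon\}$. On $E$ we have $\varrho\leq2\tilde\nu$, so it suffices to prove $\E\tilde\nu(E)=0$.

By Proposition \ref{prop:good} and the Borel--Cantelli lemma, there is $K$ such that, almost surely, the $K$-good scales $r_j$ have lower density at least $1/2$ at every zero of $\tilde u$ in $[t_0,T]\times\T$. Let $Z_j$ be the set of those zeros at which $r_j$ is $K$-good. It is closed, by the Arzel\`a--Ascoli theorem.

Let $\delta>0$. Choose a finite union $E'$ of sets $A\times(a,b]\times I$, with $A\in\F_a$ and $I$ an arc, such that $R(E\triangle E')\leq\delta$. We may take the endpoints of the arcs so that the boundaries of the rectangles $(a,b]\times I$ are $R$-null. The constants $C$ below do not depend on $\delta$, $E'$ or $j$.

Let $r=r_j$. Divide $(0,\infty)\times\T$ into cells $(s,s+r^z/(2K)]\times[x,x+r/2)$, and attach to each cell the box $(s,s+3r^z]\times(x-r,x+r)$. The boxes have bounded overlap. Call a cell \emph{selected} if $\tilde u(s)$ is $(2K,r)$-low at $x$, and its box lies in one of the rectangles $(a,b]\times I$ for which $A$ occurs. This event belongs to $\F_s$. Let $n_j$ be the number of selected cells.

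\emph{Step 1: there are few selected cells.} For a selected cell, $u(s)$ is low as well. Apply Lemma \ref{lem:push} to both solutions, starting at time $s$, with $2K$ in place of $K$ and $\Lambda=C_1+1+C_1/\epsilon$. The event $H$ is independent of $\F_s$, and on it
\[
\varrho(\varphi_r)\geq2(\Lambda-C_1)r^{1+\alpha}\geq2r^{1+\alpha},\qquad|(\nu-\tilde\nu)(\varphi_r)|\leq2C_1r^{1+\alpha}\leq\epsilon\varrho(\varphi_r).
\]
On the other hand, the definition of $E$ gives
\[
(\nu-\tilde\nu)(\varphi_r)\leq-2\epsilon\varrho(\varphi_r)+2\varrho(\varphi_r\mathbf 1_{E^c}).
\]
Therefore $\varrho(\varphi_r\mathbf 1_{E^c})\geq\epsilon r^{1+\alpha}$ on $H$. The boxes of selected cells lie in $E'$. Summing over the cells, we get
\begin{equation}\label{eq:few}
r^{1+\alpha}\,\E n_j\leq CR(E'\setminus E)\leq C\delta.
\end{equation}

\emph{Step 2: selected cells carry the good zeros.} Suppose that a cell contains a point $(t,y)\in Z_j$. Then $\tilde u(s)$ is $(K,r)$-low at $y$, hence $(2K,r)$-low at $x$. After the $(r^\alpha,r)$-rescaling at $(t,y)$, we have $\tilde u\leq2K$ on $(-1/K,0]\times(-1,1)$, and the forcing has norm at most $K$ on $Q$. Testing the equation with a cutoff gives
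\[
\tilde\nu\big([t-r^z/(2K),t]\times[y-r/2,y+r/2]\big)\leq Cr^{1+\alpha}.
\]
Letting $t$ approach the supremum of such times, we see that the part of $Z_j$ in any one cell has $\tilde\nu$-mass at most $Cr^{1+\alpha}$.

Every point of $Z_j\cap E'$ lies either in a selected cell, or within distance $Cr$ of the boundary of one of the rectangles. The mean mass of the points of the second kind tends to zero. By \eqref{eq:few},
\[
\limsup_{j\to\infty}\E\tilde\nu(Z_j\cap E')\leq C\delta.
\]

\emph{Step 3: conclusion.} By the Skorohod condition, $\tilde\nu$ is carried by the zeros of $\tilde u$. At each of them $\liminf_n\frac1n\sum_{j\leq n}\mathbf 1_{Z_j}\geq1/2$. Fatou's lemma gives $\E\tilde\nu(E')\leq2C\delta$, and hence $\E\tilde\nu(E)\leq(2C+1)\delta$. Let $\delta\to0$. Since $\epsilon$, $t_0$ and $T$ were arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
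Existence is Theorem \ref{thm:exist}. Let $(\tilde u,\tilde\nu)$ be another solution with the same initial value. Then $\tilde u\geq u$, while by Theorem \ref{thm:order}
\[
\int_\T(\tilde u-u)(t)\,dx=(\tilde\nu-\nu)((0,t]\times\T)\leq0.
\]
So $\tilde u=u$, and the equation gives $\tilde\nu=\nu$.

Now let $\tilde u$ start from $\tilde\xi$, and let $\hat u$ start from $\xi\vee\tilde\xi$. By \eqref{eq:mono}, $\hat u\geq u\vee\tilde u$ and $\hat\nu\leq\tilde\nu$. Therefore
\[
\int(u-\tilde u)^+(t)\leq\int(\hat u-\tilde u)(t)\leq\int(\xi-\tilde\xi)^+.\qedhere
\]
\end{proof}

\section{The contact set}

For an interval $I$, let $(u^{s,I},\nu^{s,I})$ be the minimal solution on $(s,\infty)\times I$ with initial value zero. It is independent of $\F_s$, and disjoint intervals give independent solutions. By Theorem \ref{thm:exist} and \eqref{eq:mono}, every minimal solution whose domain contains $(s,\infty)\times I$ satisfies
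\begin{equation}\label{eq:dom}
u\geq u^{s,I},\qquad\nu\leq\nu^{s,I}\qquad\text{on }(s,\infty)\times I.
\end{equation}
Each $(u^{s,I},\nu^{s,I})$ is a rescaled copy of $(u^0,\nu^0):=(u^{0,(-1,1)},\nu^{0,(-1,1)})$.

\begin{lem}\label{lem:upper}
(i) For intervals $J\subset[1,\infty)$, we have $\E\nu^0(J\times[-\frac34,\frac34])\leq C|J|$.

(ii) For $s\geq1$ and $r\leq1/8$, the probability that $u^0(s)$ is $(K,r)$-low at some point of $[-\frac12,\frac12]$ is at most $C_Kr^\alpha$.
\end{lem}

\begin{proof}
Let $M(J)=\E\nu^0(J\times[-\frac34,\frac34])$. By \eqref{eq:dom}, $M(J)\leq M(J-a)$ for $0\leq a<\inf J$. If $|J|\leq1/4$, average over those $a$ for which $J-a\subset[\frac12,1]$. This gives $M(J)\leq4|J|M([\frac12,1])$, and (i) follows.

On the event in (ii), Lemma \ref{lem:lower} shows that the conditional mean of $\nu^0((s+2r^z,s+3r^z]\times[-\frac34,\frac34])$ given $\F_s$ is at least $cr^{z-\alpha}$. By (i), its mean is at most $Cr^z$.
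\end{proof}

For $\delta\in(0,1/4)$, let $\mathcal R$ be the set of scales $r_j$ in $[r^{1-\delta},r^{1-2\delta}]$. Let $\mathcal L(s)$ be the set of $y\in[-\frac12,\frac12]$ at which $u^0(s)$ is $(K,\rho)$-low for some $\rho\in\mathcal R$. This set is $\F_s$-measurable.

\begin{lem}\label{lem:count}
Given $\delta,L,T$, there are $K,C$ such that the following hold for small $r$.

(i) With probability at least $1-Cr^L$, for all $s\geq1$ and all zeros $(t,y)$ of $u^0$ with $|y|\leq\frac12$ and $s\leq t\leq T\wedge(s+6r^z)$, we have $y\in\mathcal L(s)$.

(ii) For each $s\geq1$, we have $\P(\mathcal L(s)\neq\emptyset)\leq Cr^{\alpha(1-2\delta)}$.

(iii) For each $s\geq1$, with probability at least $1-Cr^L$, the set $\mathcal L(s)$ meets at most $Cr^{-3\delta}$ cells of the grid $r\mathbb Z$.
\end{lem}

\begin{proof}
Let $r_n$ be the smallest element of $\mathcal R$. For small $r$, the set $\mathcal R$ has more than $\delta n/2$ elements. By Proposition \ref{prop:good}, outside an event of probability $Cr^L$, each zero has a $K$-good scale $\rho\in\mathcal R$. Since $\rho^z/K\geq6r^z$, this proves (i). Assertion (ii) follows from Lemma \ref{lem:upper}(ii).

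For (iii), choose an integer $n_0$ with $\gamma:=(1-3\delta)/n_0\leq\alpha\delta/2$, and put $\ell_i=r^{i\gamma}/4$ for $0\leq i\leq n_0$. A cell of level $i$ is a closed cell $I$ of the grid $\ell_i\mathbb Z$ that meets $[-\frac12,\frac12]$. Let $\hat I$ be the concentric open interval of twice the length. Call $I$ \emph{marked} if $u^{s-\ell_i^z,\hat I}(s)$ is $(K,\rho)$-low at a point of $I$ for some $\rho\in\mathcal R$. By \eqref{eq:dom}, every cell that meets $\mathcal L(s)$ is marked. By scaling and Lemma \ref{lem:upper}(ii), a cell is marked with probability at most
\[
C\sum_{\rho\in\mathcal R}(\rho/\ell_i)^\alpha\leq Cr^{\alpha\delta}.
\]
Within one level, the marks of the even cells are independent, and so are those of the odd cells.

A cell of level $i-1$ meets at most $Cr^{-\gamma}$ cells of level $i$. The probability that more than $2q$ of these are marked is therefore at most $C_qr^{q\alpha\delta/2}$. There are $O(1/r)$ cells in all. So for large $q$, with probability at least $1-Cr^L$, this happens for no cell. Then $\mathcal L(s)$ meets at most $C(2q)^{n_0}$ cells of the last level, and each of these has length $r^{1-3\delta}/4$.
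\end{proof}

\begin{prop}\label{prop:up}
Almost surely, $\dim_H\mathcal T_k\leq1-k/(m+3)$ if $k<m+3$, and $\mathcal T_k=\emptyset$ if $k\geq m+3$.
\end{prop}

\begin{proof}
Suppose that $u(t)$ has $k$ zeros. There are rational $\ell,s>0$ with $t-s\in[2\ell^z,3\ell^z]$, and disjoint rational intervals $I_i$ of length $2\ell$, each having one of the zeros in its middle half. By \eqref{eq:dom}, the solutions $u^{s,I_i}$ vanish at those points too. So it is enough to take independent copies $(u_i,\nu_i)$ of $(u^0,\nu^0)$, $1\leq i\leq k$, and to prove the claims for the closed set
\[
\mathcal Z=\{t\in[2,3]:\ \text{each $u_i(t)$ has a zero in }[-\tfrac12,\tfrac12]\}.
\]
By Lemma \ref{lem:count}(i) and (ii), an interval of length $h=r^z$ meets $\mathcal Z$ with probability at most $Cr^{k\alpha(1-2\delta)}=Ch^{k(1-2\delta)/(m+3)}$. Covering $[2,3]$ by such intervals and letting $\delta\to0$ gives the dimension bound.

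Now let $k\geq m+3$, that is, $k\alpha\geq z$. For $h=2^{-n}$, put
\[
\Sigma_h=h^{1-k}\sum_J\prod_{i=1}^k\nu_i(J\times[-\tfrac34,\tfrac34]),
\]
where $J$ runs over the dyadic intervals of length $h$ in $[2,4]$. By independence and Lemma \ref{lem:upper}(i), $\E\Sigma_h\leq C$.

Let $\tau=\inf\mathcal Z$. This is a stopping time for the filtration of the $k$ noises. On $\{\tau\leq3\}$ choose zeros $x_i$ of $u_i(\tau)$ in $[-\frac12,\frac12]$. Apply Proposition \ref{prop:good} with $\delta=1/(2k)$, and the Borel--Cantelli lemma. Almost surely there are infinitely many $j$ such that every $u_i(\tau)$ is $(K,r_j)$-low at $x_i$.

Given $\F_\tau$, the $k$ solutions evolve independently. For each such $j$ and for small $h$, Lemma \ref{lem:lower} shows that the intervals $J\subset\tau+(2r_j^z,3r_j^z]$ contribute at least
\[
h^{1-k}\cdot\frac{r_j^z}{2h}\cdot(c\,r_j^{-\alpha}h)^k\geq\frac{c^k}2
\]
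to $\E[\Sigma_h|\F_\tau]$. These windows are disjoint for different $j$. Hence $\E[\Sigma_h|\F_\tau]\to\infty$ on $\{\tau\leq3\}$ as $h\to0$. Fatou's lemma gives $\P(\tau\leq3)=0$.
\end{proof}

For the lower bound we use the second moment method. From now on fix $k<m+3$ and $0<\sigma<1-k/(m+3)$. Equivalently, $\sigma>0$ and $z(1-\sigma)>k\alpha$.

\begin{lem}\label{lem:two}
Fix $T$. Let $J,J'$ run over a family of consecutive intervals of length $h$ in $[2,T]$. Put $X(J)=\nu^0(J\times[-\frac14,\frac14])$ and $g(J,J')=h^{-2}\E[X(J)X(J')]$. Then, uniformly for small $h$,
\[
\sum_{J,J'}h^2\big(h+\operatorname{dist}(J,J')\big)^{-\sigma}g(J,J')^k\leq C.
\]
\end{lem}

\begin{proof}
Choose $\delta\in(0,1/4)$ with $z(1-\sigma)>k(\alpha+4\delta)$, and let $L$ be large. Let $G_r$ be the event that assertion (i) of Lemma \ref{lem:count} holds, and that (iii) holds at all times $s\in r^z\mathbb Z\cap[1,T]$. We may arrange that $\P(G_r^c)\leq Cr^{2L}$. Then
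\begin{equation}\label{eq:bad}
\E[X([2,T])^2\mathbf 1_{G_r^c}]\leq Cr^L.
\end{equation}

Let $I$ run over the cells of $r\mathbb Z$ that meet $[-\frac14,\frac14]$. For $J'\subset[s+r^z,\infty)$, put $U_I=\nu^{s,\hat I}(J'\times I)$. These variables are independent of $\F_s$. By \eqref{eq:dom}, scaling and Lemma \ref{lem:upper}(i),
\[
\nu^0(J'\times I)\leq U_I,\qquad\E U_I\leq Cr^{-\alpha}h.
\]
Suppose that $J$ precedes $J'$ at distance at least $2r^z$. Taking $s=\sup J$ and summing over all $I$, we get
\begin{equation}\label{eq:crude}
g(J,J')\leq Cr^{-1-\alpha}.
\end{equation}
This handles all pairs at distance larger than a fixed small constant.

Next consider the pairs at distance in $[2r^z,4r^z)$, where $2r^z=2^ih$ and $i\geq0$. Let $s$ be the first point of $r^z\mathbb Z$ with $s\geq\sup J$. Then $J'\subset[s+r^z,s+6r^z]$. On $G_r$, only the cells that meet $\mathcal L(s)$ contribute to $X(J')$, and there are at most $Cr^{-3\delta}$ of them. Conditioning on $\F_s$ gives
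\[
h^{-2}\E[X(J)X(J')\mathbf 1_{G_r}]\leq Cr^{-\alpha-3\delta}.
\]
There are at most $Cr^z/h^2$ such pairs. Use \eqref{eq:bad} and \eqref{eq:crude} for the part of $g$ that comes from $G_r^c$. Altogether, these pairs contribute at most
\[
Cr^{-z\sigma}\big(r^{z-k(\alpha+3\delta)}+r^{L-(k-1)(1+\alpha)}\big).
\]
Both exponents of $r$ are positive, so the sum over $i$ is bounded.

There remain the equal and the adjacent intervals. Take $r^z=h$, and $s\in r^z\mathbb Z$ with $J'\subset[s+r^z,s+3r^z]$. By scaling, the variables $U_I/r^{1+\alpha}$ have bounded moments of all orders. So $\max_IU_I\leq r^{1+\alpha-\delta}$ outside an event of probability $Cr^{2L}$. If this bound and $G_r$ both hold, then $X(J')\leq Cr^{1+\alpha-4\delta}$. Hence
\[
\E X(J')^2\leq Cr^{1+\alpha-4\delta}h+Cr^L\leq Ch^2r^{-\alpha-4\delta}.
\]
By the Cauchy--Schwarz inequality, these $O(1/h)$ pairs contribute at most $Cr^{z(1-\sigma)-k(\alpha+4\delta)}$, which is bounded.
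\end{proof}

\begin{prop}\label{prop:low}
For each $K$ there is $c>0$ with the following property. If $r\leq1/8$ and $\xi$ is $(K,r)$-low at some $x\in\T$, then
\[
\P\big(\dim_H(\mathcal T_k\cap[2r^z,3r^z])\geq\sigma\big)\geq c.
\]
\end{prop}

\begin{proof}
Make the $(r^\alpha,r)$-rescaling at $(0,x)$. Split $(-1,1)$ into $k$ equal open intervals $I_i$, and let $I_i'$ be the closed middle quarter of $I_i$. For dyadic $J\subset(2,3]$ of length $h$, put $X_i(J)=\nu(J\times I_i')$. Let $\mu_h$ be the measure on $[2,3]$ with density $h^{-k}\prod_iX_i(J)$ on $J$.

By \eqref{eq:mono}, $X_i(J)$ decreases when a bounded non-negative function is added to the noise. Its conditional expectation, given the integrals of the noise over the cells of a finite partition, is thus a non-negative, non-increasing function of independent variables. Harris' inequality \cite{H} says that such functions are positively correlated. Refining the partition and using Lemma \ref{lem:lower}, we get
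\[
\E\prod_iX_i(J)\geq\prod_i\E X_i(J)\geq(ch)^k.
\]
So $\E\mu_h([2,3])\geq c^k$.

By \eqref{eq:dom}, $X_i(J)\leq\nu^{0,I_i}(J\times I_i')$, and the right sides are independent for different $i$. Scaling and Lemma \ref{lem:two} give
\[
\E\iint|t-t'|^{-\sigma}\mu_h(dt)\mu_h(dt')\leq C.
\]
This energy also dominates $\mu_h([2,3])^2$. By the Paley--Zygmund and Markov inequalities, there are $c',C'>0$ such that, with probability at least $c'$, the measure $\mu_h$ has mass at least $c^k/2$ and energy at most $C'$. With probability at least $c'$, this happens for infinitely many $h$.

A weak limit point is then a non-zero measure of finite $\sigma$-energy. Since $\nu$ is carried by the closed set $\{u=0\}$, the limit is carried by the times at which $u$ has a zero in every $I_i'$. That set of times therefore has dimension at least $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contact}]
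Proposition \ref{prop:up} gives (i) and the upper bound in (ii). For rational $q>0$, let $\tau$ be the first time $t\geq q$ at which $u(t)$ has a zero. On $\{\tau=\infty\}$, the measure $\nu$ vanishes after time $q$. Then $\int_\T u(t)\,dx$ evolves as a Brownian motion and stays positive for ever, which has probability zero. So $\tau<\infty$ almost surely, and $\mathcal T_1$ is unbounded.

Fix $T$. By Proposition \ref{prop:good} there is $K$ such that, almost surely on $\{\tau\leq T\}$, the function $u(\tau)$ is $(K,r_j)$-low at one of its zeros for infinitely many $j$. Put
\[
A_\epsilon=\{\dim_H(\mathcal T_k\cap(\tau,\tau+\epsilon))\geq\sigma\}.
\]
By the strong Markov property and Proposition \ref{prop:low}, $\P(A_\epsilon|\F_\tau)\geq c$ on $\{\tau\leq T\}$, with $c$ independent of $\epsilon$. As $\epsilon\to0$, the events $A_\epsilon$ decrease to an event $A\in\F_{\tau+}=\F_\tau$. Hence $\mathbf 1_A\geq c$ on $\{\tau\leq T\}$, and so $\P(A)=1$.

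Every open interval that meets $\mathcal T_1$ contains one of the times $\tau$. Letting $\sigma$ increase to $1-k/(m+3)$ proves (ii). Finally, the largest integer smaller than $m+3$ is $\lceil m\rceil+2$.
\end{proof}

\end{document}
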